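\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Int}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\title{Connected sums of tight contact manifolds can be overtwisted}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every odd dimension $\geq 25$ there are closed tight contact manifolds whose connected sum is overtwisted. The proof uses Weinstein domains associated to Moore spaces, with tightness coming from symplectic homology in positive characteristic and overtwistedness from the $h$-principle for loose Legendrians.
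\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given contact manifolds $Y$ and $Y'$ of the same dimension, Meckert \cite{Me} and Weinstein \cite{We} showed that $Y\#Y'$ carries a natural contact structure. In dimension $3$, Colin \cite{Co} proved that this contact structure is tight whenever both summands are tight, a basic step in reducing the study of tight contact $3$-manifolds to the prime case. Borman--Eliashberg--Murphy \cite{BEM} extended the division into tight and overtwisted contact structures to all dimensions. To our knowledge, it has since been open whether Colin's theorem holds in any dimension $\geq 5$.

The usual sources of tight contact manifolds suggest that it should. Liouville fillable manifolds are tight \cite{Ni,BEM}, and their connected sums are Liouville fillable. Manifolds with non-zero contact homology are tight \cite{BvK,CMP}, and this property also passes to connected sums. One can apply such tests to a covering space, as Avdek--Zhou \cite{AZ} do in their study of Bourgeois' contact structures, but coverings of the summands assemble to a covering of the sum. In this paper we show that Colin's theorem nevertheless fails in high dimensions.

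\begin{thm}\label{thm:main}
In every odd dimension $\geq 25$ there are closed tight contact manifolds $Y$ and $Y'$ such that $Y\#Y'$ is overtwisted.
\end{thm}

The reason is arithmetic. Informally, a contact manifold can be tight in some characteristics and not in others, and a connected sum needs a characteristic common to all of its summands. Theorem \ref{thm:main} is the case $r=2$, $Y=Y_2$, $Y'=Y_3$ of the following.

\begin{thm}\label{thm:gcd}
Let $r\geq 2$ and $n\geq 6r$. There are closed connected contact manifolds $Y_2,Y_3,Y_4,\dots$ of dimension $2n+1$ such that the following hold for all integers $m_1,\dots,m_k\geq 2$.
\begin{enumerate}
\item If $\gcd(m_1,\dots,m_k)>1$, then $Y_{m_1}\#\cdots\#Y_{m_k}$ is tight. So is its connected sum with any Liouville fillable contact manifold.
\item If $\gcd(m_1,\dots,m_k)=1$ and $k\leq r$, then $Y_{m_1}\#\cdots\#Y_{m_k}$ is overtwisted.
\end{enumerate}
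\end{thm}

Consequently, any prescribed pattern of tight and overtwisted sums occurs, provided that sub-sums of tight sums are tight.

\begin{cor}
Let $\Delta$ be a simplicial complex with vertex set $\{1,\dots,r\}$, $r\geq2$. In every odd dimension $\geq 12r+1$ there are closed tight contact manifolds $Y^1,\dots,Y^r$ such that $\#_{i\in I}Y^i$ is tight if and only if $I$ is a face of $\Delta$.
\end{cor}

Indeed, label the maximal faces by distinct primes and put $Y^i=Y_{m_i}$, where $m_i$ is the product of the labels of the maximal faces containing $i$.

Contact homology cannot account for Theorem \ref{thm:gcd}. The connected sum cobordism gives a unital map of $\Q$-algebras $CH(Y\#Y')\to CH(Y)\otimes CH(Y')$ \cite{Pa}, so $CH(Y_p)=0$ for all primes $p$ with at most one exception. Our examples have infinite fundamental group, and we do not know what happens in dimensions $5$ through $23$.

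\subsection{Outline}

Let $N$ be an overtwisted contact manifold and $X$ a small Liouville domain. The product $N\times X$ is tight when $X$ is a disc \cite{HMP}, and it contains a plastikstufe \cite{Ni} when $X$ is a disc cotangent bundle of a closed manifold. We use domains lying between these extremes. They are the subdomains $X_m\subset T^*S^5$ of Lazarev--Sylvan \cite{LS}, who built on work of Abouzaid--Seidel \cite{AS}. The wrapped Fukaya category of $X_m$ is that of $T^*S^5$ with $m$ inverted. The manifold $Y_m$ will contain $N\times X_m$.

In \S\ref{sec:products} we show that $Y$ is tight if $Y\times Z$ embeds in a Liouville fillable manifold for some small Liouville domain $Z$ whose symplectic homology is non-zero over some field. We also show how to pass from open to closed examples. As in \cite{AZ}, the closed manifold is then studied through an infinite cyclic covering.

In \S\ref{sec:moore} we recall the $X_m$ and construct Weinstein domains $Z_m$. The symplectic homology of $Z_m$ is non-zero modulo each prime dividing $m$, yet $X_m\times Z_m$ embeds in a subcritical manifold. This will make $Y_m$ tight. Two devices in that section, the use of joins and the exchange of two factors by a rotation, are modelled on arguments of Lazarev--Sylvan--Tanaka \cite{LST}.

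In \S\ref{sec:loose} we replace the standard Legendrian unknot by a singular skeleton with $2^r$ Legendrian cells. When the $m_i$ have no common factor, the unknot can be pushed off one of these cells. It is then loose as soon as the other cells are loose. Here we use Murphy's $h$-principle \cite{Mu1} one cell at a time, as for the loose Weinstein hypersurfaces of \cite{El}.

Finally, in \S\ref{sec:proof} we construct $Y_m$ and show that each of the remaining cells is made loose by one of the summands. The idea that a family of overtwisted discs produces loose charts goes back to Murphy--Niederkr\"uger--Plamenevskaya--Stipsicz \cite{MNPS}.

\section{Products with Liouville domains}\label{sec:products}

\subsection{Prerequisites}\label{sec:prereq}

All contact structures are cooriented. For a Liouville domain $(X,\lambda)$ we write $\widehat X$ for the completion, $\phi^t$ for the Liouville flow, $\Sk(X)$ for the skeleton, and $X_\epsilon=\phi^{\log\epsilon}(X)$. Corners of products are rounded without mention. An embedding $i\colon (X',\lambda')\to(\widehat X,\lambda)$ is \emph{exact} if $i^*\lambda-\lambda'$ is exact.

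If $X$ is Weinstein, then $\Sk(X)$ is the union of the stable manifolds of the zeros of the Liouville field. These are isotropic open discs, which we call \emph{cells}. The unstable manifold in $\widehat X$ of a zero of index $\frac12\dim X$ is its \emph{cocore}. In our examples all cocores are properly embedded. The backward flow then carries a compact set disjoint from a cocore into any neighborhood of the skeleton with the corresponding cell deleted.

Let $(N,\alpha)$ be a contact manifold, not necessarily closed. Then $\alpha+\lambda$ is a contact form on $N\times\widehat X$. If $\kappa\colon N\to N'$ satisfies $\kappa^*\alpha'=e^g\alpha$, then the lift
\[
\kappa_X(x,v)=(\kappa(x),\phi^{g(x)}(v))
\]
satisfies $\kappa_X^*(\alpha'+\lambda)=e^g(\alpha+\lambda)$, because $\lambda$ vanishes on the Liouville field. The lift maps $N\times\Sk(X)$ to $N'\times\Sk(X)$. So the germ of $N\times \widehat X$ along $N\times\Sk(X)$ does not depend on $\alpha$. By an \emph{embedding of $N\times X$} we mean a codimension zero contact embedding of this germ.

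A compactly supported contact isotopy of $N$ lifts in this way. The lift can be cut off outside of any neighborhood of $N\times\Sk(X)$ without changing it near $N\times \Sk(X)$.

Suppose that $i\colon X'\to\widehat X$ is exact and that $N'\Subset N$. For small $\epsilon$, the manifold $N'\times X'_\epsilon$ embeds in any given neighborhood of $N\times\Sk(X)$. To see this, conjugate $i$ by the two Liouville flows. This makes its image close to $\Sk(X)$ and makes the primitive of $i^*\lambda-\lambda'$ small. Then correct for this primitive using the Reeb flow of $N$.

\subsection{Parametrized handles}

A \emph{Liouville handle} is a compact Liouville cobordism $H$ with corners, whose Liouville field points inward along $\partial_-H$ and outward along $\partial_+H$, where $\partial H=\partial_-H\cup\partial_+H$. If $\partial_-H$ is identified with a domain in a contact manifold $N$, we obtain a contact manifold $N^H$ by replacing $\partial_-H$ with $\partial_+H$. If $N$ bounds a Liouville domain $M$, then $N^H$ bounds $M\cup H$. Weinstein handles are examples, and the $1$-handle gives the contact connected sum.

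Suppose that $N\times X$ is embedded in a contact manifold $Y$. For small $\epsilon$, the product $H\times X_\epsilon$ is a Liouville handle which can be attached to $Y$ along $\partial_-H\times X_\epsilon$. The resulting contact manifold contains $N^H\times X$. We call this an \emph{$X$-parametrized} handle attachment. For example, the $V$-parametrized $2$-dimensional $1$-handle gives the Liouville connect sum \cite{Av} along two copies of a Liouville hypersurface $V$.

\subsection{A criterion for tightness}

\begin{defn}
Let $Z$ be a Liouville domain. A contact manifold $Y$, not necessarily closed, is \emph{$Z$-fillable} if for every open $Y'\Subset Y$ there is an embedding of $Y'\times Z$ in the boundary of a Liouville domain.
\end{defn}

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item Liouville fillable contact manifolds are $Z$-fillable.
\item A $Z$-fillable manifold is $(Z\times Z')$-fillable for every $Z'$.
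\item The class of $Z$-fillable manifolds is closed under passing to open subsets, taking disjoint unions, and attaching Liouville handles.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2), note that $\partial M\times Z$ embeds in $\partial(M\times Z)$. In (3) only the handles need comment. If $\partial_-H\subset Y'$ and $Y'\times Z$ is embedded in $\partial M$, attach the $Z$-parametrized handle to $M$.
\end{proof}

\begin{prop}\label{prop:tight}
Suppose that $SH(Z;\F)\neq0$ for some field $\F$. Then every $Z$-fillable contact manifold $Y$ of dimension $\geq5$ is tight.
\end{prop}

\begin{proof}
Suppose that $Y$ is overtwisted. By a theorem of Murphy \cite{Mu2} and the $h$-principle \cite{BEM}, its symplectization $SY$ contains a closed exact Lagrangian torus $L$. (One glues the standard disc bounded by the Legendrian unknot, which is loose, to a Lagrangian cap \cite{EMu}.)

The map $(t,y,v)\mapsto(t,y,\phi^t(v))$ identifies the symplectization of $Y\times\widehat Z$ with $SY\times\widehat Z$. Since $Y$ is $Z$-fillable, a small copy $W$ of $D^*L\times Z$ therefore has an exact embedding $i$ into the symplectization of $\partial M$, for some Liouville domain $M$. We view this symplectization as a subset of $\widehat M$.

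The maps $\phi^t_M\circ i\circ\phi_W^{-t}$, $t\geq0$, form an isotopy of exact embeddings of $W$. For large $t$ the image is disjoint from $i(W)$. So $i(W)$ is displaceable by a Hamiltonian isotopy of $\widehat M$.

An exactly embedded, displaceable Liouville domain has vanishing symplectic homology; see \cite{CF}, \cite[\S13]{Ri} and \cite[\S9]{CO}. The argument is an action estimate and applies over any field. Hence $SH(W;\F)=0$. On the other hand, the K\"unneth formula \cite{Oa} gives
\[
SH(W;\F)\cong SH(D^*L;\F)\otimes SH(Z;\F).
\]
The first factor is the homology of the free loop space of a torus, so the product is non-zero. This is a contradiction.
\end{proof}

\subsection{From open to closed manifolds}

We use two results of convex hypersurface theory in dimension $2n+1$; see \cite[\S1]{HH} and \cite{BHH}, and \cite{Sa} for contact handles.
\begin{itemize}
\item Every closed hypersurface can be $C^0$-approximated by a Weinstein convex one.
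\item Every compact contact manifold with Weinstein convex boundary has a partial open book decomposition. In particular, it is obtained from a contact handlebody $V\times[0,1]$, with $V$ Weinstein, by attaching contact handles of index $\geq n+1$.
\end{itemize}

\begin{prop}\label{prop:closed}
Let $Y^\circ$ be a connected $Z$-fillable contact manifold and let $K\subset Y^\circ$ be compact. There is a closed connected contact manifold $Y$ which contains a neighborhood of $K$ and has a $Z$-fillable infinite cyclic covering.
\end{prop}

\begin{proof}
Choose a compact connected domain $Y'\subset Y^\circ$ with Weinstein convex boundary and with $K\subset\Int Y'$. The double of $Y'$ is almost contact. So by \cite{BEM}, the contact structure on $Y'$ extends to a closed manifold $Y^c$. Decompose the complement of $Y'$ as above and read its handles upside down. We obtain
\[
Y^c=Y''\cup\big(V\times[0,1]\big),
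\]
where $Y''$ is obtained from $Y'$ by attaching contact handles of index $\leq n$. We regard $V=V\times\{\frac12\}$ as a Weinstein hypersurface in $Y^c$.

We claim that $Y^c\setminus\Sk(V)$ is $Z$-fillable. Suppose that a domain $Y_1$ has a $Z$-fillable neighborhood, and that $Y_2$ is obtained from $Y_1$ by attaching a contact handle of index $j\leq n$. The core of this handle is an isotropic disc. We may assume that it meets the neighborhood in a collar $S^{j-1}\times[0,2\delta)$.

Attach a Weinstein $j$-handle to the neighborhood along $S^{j-1}\times\{\delta\}$. For the framing, use the collar direction together with a trivialization of the conformal symplectic normal bundle of the core. In the resulting $Z$-fillable manifold, the annulus $S^{j-1}\times[0,\delta)$ closes up to an isotropic disc over which that trivialization extends. By the isotropic neighborhood theorem, the union of $Y_1$ and the core has a $Z$-fillable neighborhood. The backward flow of the contact vector field of the handle carries a neighborhood of $Y_2$ into it.

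By induction $Y''$ has a $Z$-fillable neighborhood. The contact dilation of $V\times[0,1]$ pushes every compact subset of $Y^c\setminus\Sk(V)$ into this neighborhood, which proves the claim.

Now let $\Sigma$ be a compact Liouville surface. Each $b\in\partial\Sigma$ gives a Weinstein hypersurface $V\times\{b\}\subset\partial(V\times\Sigma)$, which we call a \emph{page}. For distinct points $y_1,\dots,y_k\in\partial\Sigma$, let $P(\Sigma;y_1,\dots,y_k)$ be the Liouville connect sum of $\partial(V\times\Sigma)$ with $k$ copies of $(Y^c,V)$ along the pages over the $y_i$. In other words, a standard neighborhood of each of these pages is replaced by $Y''$.

All Liouville structures on an oriented surface are homotopic. By Gray's theorem, this contact manifold and its pages over unmarked points therefore depend only on the diffeomorphism type of the marked surface. The handle description of the connect sum \cite{Av} gives two further properties.
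\begin{enumerate}
\item[(a)] A disc with one marked point gives $Y^c$, and the pages are parallel copies of $V$.
\item[(b)] Connect sum along the pages over two unmarked points has the effect of attaching a $1$-handle to $\Sigma$ at these points.
\end{enumerate}

Let $Y=P(A;y)$, where $A$ is an annulus. It contains $Y''$, and hence a neighborhood of $K$. The universal covering of $A$ determines an infinite cyclic covering $\widetilde Y\to Y$.

A compact subset of $\widetilde Y$ lies over a rectangle having marked points $y_1,\dots,y_k$ on one side. Cap off the two ends of the rectangle to obtain a Liouville disc $\Sigma$. Choose points $b_1,\dots,b_k\in\partial\Sigma$ in one of the caps so that the cyclic order is $y_1,\dots,y_k,b_k,\dots,b_1$. Our compact set embeds in the complement of the pages over the $b_i$ in $P(\Sigma;y_1,\dots,y_k)$.

This marked disc is a boundary connected sum of $k$ discs, of which the $i$th contains $y_i$ and $b_i$. By (a) and (b), our compact set thus embeds in an iterated Liouville connect sum of $k$ copies of $Y^c\setminus\Sk(V)$. That manifold is $Z$-fillable by the claim and Lemma \ref{lem:closure}.
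\end{proof}

\section{Weinstein domains from Moore spaces}\label{sec:moore}

\subsection{The domains $X_m$}

This subsection recalls a construction from \cite{AS,LS}. Let $m\geq2$. The image of the unit disc under $z\mapsto(z^m,(1-|z|)z)\in\C^2$ is a Moore space $S^1\cup_mD^2$. Let $U_m\subset S^4=\C^2\cup\{\infty\}$ be a regular neighborhood of it. By Alexander duality, $U_m$ and its complement both have reduced homology $\Z/m$, concentrated in degree $1$.

Choose a smooth function $f_m\colon\R^5\to\R$ which is homogeneous of degree $2$ outside of the unit ball. We require that its restriction to $S^4$ has $0$ as a regular value, with sublevel set $U_m$. Then $f_m$ has no critical points outside of the unit ball. Let
\[
D_m=\{x+i\nabla f_m(x)\ :\ x\in\R^5\}\subset\C^5.
\]
This Lagrangian disc is conical at infinity, and is disjoint from $\R^5$ there.

The manifold $T^*S^5$ is the completion of a ball $B\subset\C^5$ with a Weinstein handle attached along $\partial B\cap\R^5$. The zero section is the union of $B\cap\R^5$ with the core, and the cocore is a cotangent fiber $F_\infty$. Take $B$ large and the handle thin. Then $D_m$ and the strip $\{|x|\leq1\}\times i\R^5$ lie in the part of $\C^5$ which is shared with $T^*S^5$.

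We view $D_m$ as a Lagrangian in $T^*S^5$. It is disjoint from $F_\infty$, also at infinity. So it lies over a compact subset of a chart $\R^5=S^5\setminus\{\infty\}$.

\begin{lemma}\label{lem:Xm}
\begin{enumerate}
\item There is a Weinstein form $\lambda_m=\lambda_{\can}+dh_m$ on $T^*S^5$, with $h_m$ compactly supported, which has exactly two zeros of index $5$. Their cocores are $F_\infty$ and $D_m$.
\item If $p$ is a prime dividing $m$, then $HF(S^5,D_m;\F_p)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graphs of $t\nabla f_m$ give an isotopy from $\R^5$ to $D_m$ through Lagrangians which are conical at infinity. So $D_m$ is the image of $\R^5$ under a symplectomorphism of $\C^5$ which preserves the radial Liouville form outside of a compact set. We may assume that this set lies in $B$.

A compactly supported exact change turns the radial form into a Weinstein form with three zeros, of indices $0$, $4$ and $5$, for which $\R^5$ is the cocore. Transporting this form by our symplectomorphism gives (1).

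The Floer complex of $S^5$ and $D_m$ is the Morse complex of $f_m$. It computes $H^*(\R^5,\{f_m\ll0\})\cong\widetilde H^{*-1}(U_m)$; see \cite{AS,LS}. This gives (2).
\end{proof}

Write $C_\infty$ and $C_m$ for the cells of $\lambda_m$ whose cocores are $F_\infty$ and $D_m$. The corresponding handles are attached simultaneously to a subcritical domain $B_m$. Define $X_m$ to be the union of $B_m$ and the handle with core $C_\infty$. So $X_m$ is a Weinstein subdomain of $(T^*S^5,\lambda_m)$ which is disjoint from $D_m$, and
\[
\Sk(X_m)=\Sk(B_m)\cup C_\infty,\qquad \Sk(T^*S^5,\lambda_m)=\Sk(X_m)\cup C_m.
\]

\subsection{Coprime discs}

\begin{lemma}\label{lem:coprime}
Suppose that $\gcd(m_1,\dots,m_r)=1$, and let $Q=(S^5)^r$. There is a compactly supported Hamiltonian isotopy of $T^*Q$ which moves the zero section off $D_{m_1}\times\cdots\times D_{m_r}$.
\end{lemma}

\begin{proof}
Consider $f(x_1,\dots,x_r)=\sum f_{m_i}(x_i)$ on $\R^{5r}$. Its gradient has linear growth and is bounded below outside of a compact set. It differs by a bounded amount from the corresponding sum of homogeneous functions. So for large $c$, the level $f^{-1}(-c)$ is homotopy equivalent to the set where that sum is negative. This set is homotopy equivalent to the join $U_{m_1}*\cdots*U_{m_r}$. Likewise $f^{-1}(c)$ is homotopy equivalent to the join of the complements of the $U_{m_i}$.

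Both joins are simply connected, since $r\geq2$ and the factors are connected. Up to shift and chain homotopy, the reduced chain complex of each is the tensor product of the complexes $\Z\xrightarrow{m_i}\Z$. Every $m_i$ acts on this tensor product by a null-homotopic map, so it is acyclic. Thus both levels are contractible.

The cobordism $f^{-1}[-c,c]$ is a deformation retract of $\R^{5r}$. So it is a simply connected $h$-cobordism of dimension $\geq10$, which the gradient flow trivializes outside of a compact set. By the $h$-cobordism theorem \cite{Mi}, applied relative to this trivialization, there is a compactly supported function $g$ such that $f-g$ has no critical points.

Replacing $f_{m_i}$ by $t^2f_{m_i}(\cdot/t)$ with $0<t\leq1$ changes $D_{m_i}$ by a compactly supported Hamiltonian isotopy of $T^*S^5$. We may therefore assume that $g$ is supported in the product of the unit balls. Over this product, replace $\R^{5r}\subset\C^{5r}$ by the graph of $\nabla g$. This is a Hamiltonian isotopy of the zero section of $T^*Q$. The intersections of the result with $\prod D_{m_i}$ correspond to critical points of $f-g$, so there are none.
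\end{proof}

\subsection{The domains $Z_m$}

Make a compactly supported exact change of $\lambda_m$ near its two zeros of index $5$, preserving the skeleton and the cocores. We arrange that each cocore is the central fiber of an embedded copy of $T^*B^5$ with its canonical Liouville form, where $B^5$ is a ball in the corresponding cell. This flattened form is used only in the present subsection.

Let $S^1=\R/2\pi\Z$ and $W=T^*S^1\times T^*S^5$. Then $W$ contains the cotangent bundles of two disjoint copies of $S^1\times B^5$. Let $G$ be the connected sum of these two copies, performed at the point $(0,0)$ in each. Define $\widehat Z_m$ by replacing the two cotangent bundles in $W$ with $T^*G$. We record two features of this Liouville manifold.

First, the modification takes place over a short interval $I_0\subset S^1$ containing $0$. So $\widehat Z_m$ contains $T^*(S^1\setminus I_0)\times T^*S^5$ as an open subset.

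Second, $Z_m$ is obtained from the subcritical domain $D^*S^1\times B_m$ by attaching the cotangent bundle of $G$ along $\partial G$. Since $G$ is connected, it has a handle decomposition relative to its boundary with a single top handle, centered at any interior point we choose. So after the usual Morse perturbation, $\widehat Z_m$ is Weinstein with a single zero of index $6$. We can take its cocore to be
\[
R=T^*_\pi S^1\times D_m.
\]

\begin{prop}\label{prop:Zm}
\begin{enumerate}
\item If $p$ is a prime dividing $m$, then $SH(Z_m;\F_p)\neq0$.
\item There is an exact embedding of $X_m\times Z_m$ in $\widehat V\times\C$, for some Weinstein domain $V$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Wrapped Floer groups are unital modules over symplectic homology \cite{Ri}. So it suffices to show that the wrapped Fukaya category $\cW(\widehat Z_m)$ over $\F_p$ is non-zero. We use trivial background class and $\Z$-gradings. A grading structure on $W$ induces one on $\widehat Z_m$, because the neck of the connected sum is simply connected.

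Write $\widehat Z_m=O_1\cup O_2$ as a union of Liouville sectors. Here $O_1$ is $W$ with the cotangent bundles of two small $6$-balls removed, and $O_2=T^*(S^5\times[0,1])$ is the neck. The two sectors meet along two hypersurfaces, each having a neighborhood $T^*(S^5\times[0,1])$. We use the following results.
\begin{itemize}
\item Let a Liouville manifold be the union of two sectors meeting along a hypersurface with Weinstein fiber. Then the homotopy pushout of their wrapped Fukaya categories, over that of a neighborhood of the hypersurface, maps fully faithfully to the wrapped Fukaya category of the union \cite[Theorem 1.28]{GPS2}.
\item Modules over the wrapped Fukaya category of the cotangent bundle of a compact spin manifold, possibly with boundary, are derived local systems on that manifold. The stalks are the values on cotangent fibers \cite{Ab,GPS3}.
\end{itemize}
It is therefore enough to find modules over $\cW(O_1)$ and $\cW(O_2)$, not both zero, which are isomorphic on the overlap.

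Let $E$ be the graded $\F_p$-vector space of countably infinite dimension in every degree. On $O_2$, take the constant local system with stalk $E$. On $O_1$, take the restriction of the $\cW(W)$-module $CF(L,-)\otimes E$, where $L=S^1\times S^5$ is the zero section.

Each component of the overlap lies in the cotangent bundle of a $6$-ball in $W$. So the second module is a constant local system on each component. Its two stalks are
\begin{align*}
HF(L,T^*_0S^1\times F_\infty)\otimes E&\cong E,\\
HF(L,T^*_0S^1\times D_m)\otimes E&\cong HF(S^5,D_m)\otimes E.
\end{align*}
By Lemma \ref{lem:Xm}, $HF(S^5,D_m)$ is non-zero and finite dimensional. Hence the second stalk is also isomorphic to $E$, and the modules agree on the overlap.

(2) Let $F\subset T^*S^5$ be the fiber over the origin of the chart $\R^5=S^5\setminus\{\infty\}$. Give $T^*S^5$ the Weinstein structure with two zeros whose cocore is $F$. Then $T^*S^5\times\widehat Z_m$ has a single zero of middle index, with cocore $F\times R$.

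This cocore lies in the open subset
\[
T^*\big(\R^5\times(S^1\setminus I_0)\times\R^5\big)\subset T^*S^5\times\widehat Z_m,
\]
over a compact subset of the base. The map $(x,\theta,y)\mapsto(y,\theta,-x)$ is the end of a path of rotations. So there is a compactly supported isotopy of the base whose time-one map agrees with it near that compact subset. Lift this isotopy to the cotangent bundle and extend by the identity. We obtain a Hamiltonian diffeomorphism $\rho$ of $T^*S^5\times\widehat Z_m$ with
\[
\rho(F\times R)=\rho(F\times T^*_\pi S^1\times D_m)=D_m\times T^*_\pi S^1\times F.
\]

The right-hand side is disjoint from $X_m\times Z_m$, because $D_m$ is disjoint from $X_m$. So $\rho^{-1}(X_m\times Z_m)$ misses the only cocore. The backward Liouville flow carries it into a subcritical Weinstein subdomain. Rescaling inside the completion of that subdomain gives an exact embedding of $X_m\times Z_m$. By Cieliebak's splitting theorem \cite[\S14.4]{CE}, this completion has the form $\widehat V\times\C$.
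\end{proof}

\begin{cor}\label{cor:NX}
Let $N$ be a Euclidean space of odd dimension $\geq3$ with any contact structure, and let $N'\Subset N$ be open. Then $N'\times\Int (X_m)_\epsilon$ is $Z_m$-fillable for small $\epsilon$.
\end{cor}

\begin{proof}
Gromov's $h$-principle for isocontact embeddings holds for open manifolds in codimension $2$ \cite[\S12.3]{EMi}. So $N$ embeds in the standard contact sphere $S$ of dimension $\dim N+2$. The normal bundle is trivial, as $N$ is contractible.

Choose $N'\Subset N''\Subset N$. Then $N''\times D^2$ embeds in $S$. Hence $N''\times (D^2\times V)$ embeds in the boundary of the product of a ball with $V$. By Proposition \ref{prop:Zm}(2) and \S\ref{sec:prereq}, so does $N'\times(X_m\times Z_m)_\epsilon$ for small $\epsilon$.
\end{proof}

\section{Loose cells}\label{sec:loose}

\subsection{Loose charts in products}

A \emph{loose chart} \cite{Mu1} for a Legendrian of dimension $d\geq2$ is a contact embedding of a product of two factors. The first is a cube in $\R^3$ containing a Legendrian zigzag of action $a$. The second is the cotangent disc bundle of radius $\rho$ over a $(d-1)$-disc of radius $\rho$. The chart must meet the Legendrian exactly in the product of the zigzag with the zero section, and $a/\rho^2$ must be smaller than a universal constant.

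A connected Legendrian is \emph{loose} in an open set if it has a loose chart there. We use the following facts.
\begin{enumerate}
\item[(L1)] By an isotopy supported in a given loose chart, one can produce in it loose charts with a fixed smaller $\rho$ and arbitrarily small $a$ \cite[\S4]{Mu1}.
\item[(L2)] Two loose Legendrian embeddings which are formally isotopic are isotopic, by an isotopy homotopic to the given formal one. This also holds for compactly supported isotopies of properly embedded Legendrians \cite{Mu1}. The same is true of subcritical isotropic embeddings, with no looseness hypothesis \cite[Chapter 7]{CE}.
\item[(L3)] A Legendrian with overtwisted complement is loose. A contact manifold in which the standard Legendrian unknot is loose is overtwisted \cite{CMP}.
\end{enumerate}

\begin{lemma}\label{lem:product}
Let $\Lambda\subset N$ be a loose Legendrian and let $X$ be a Liouville domain. Let $C$ be a connected open subset of $\Sk(X)$ which is a Lagrangian submanifold and is invariant under the Liouville flow. For every neighborhood $\cU$ of $N\times\Sk(X)$, the Legendrian $\Lambda\times C$ is loose in
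\[
\cU\setminus\big(\Lambda\times(\Sk(X)\setminus C)\big).
\]
\end{lemma}

\begin{proof}
Fix a loose chart for $\Lambda$ and use its standard contact form. Choose $\epsilon$ so that the product of this chart with $X_\epsilon$ lies in $\cU$. Choose a small cotangent disc bundle in $X_\epsilon$ which meets $\Sk(X)$ only in its zero section, a disc in $C$. On it, the Liouville form differs from the canonical one by the differential of a function vanishing on the zero section. A shear in the Reeb direction removes this difference and fixes $N\times C$.

Now apply (L1) to make the action of the zigzag very small compared with the sizes of both cotangent disc bundles. Call the resulting Legendrian $\Lambda'$. Then $\Lambda'\times C$ has a loose chart in $\cU$ which is disjoint from $\Lambda'\times(\Sk(X)\setminus C)$.

The isotopy from $\Lambda$ to $\Lambda'$ lifts to a contact isotopy supported in $\cU$. The lift carries $\Lambda\times C$ to $\Lambda'\times C$ and $\Lambda\times\Sk(X)$ to $\Lambda'\times\Sk(X)$. Pull the chart back by it.
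\end{proof}

\subsection{An $h$-principle for isotropic complexes}

Let $J$ and $Y$ be contact manifolds of dimension $2n+1\geq5$. A \emph{formal isotopy} between contact embeddings $e_0,e_1\colon J\to Y$ consists of a smooth isotopy $e_t$ and a homotopy of the family $de_t$. The homotopy runs through bundle isomorphisms, is fixed for $t=0,1$, and ends at maps preserving the cooriented contact hyperplanes and their conformal symplectic structures.

\begin{lemma}\label{lem:hprinciple}
Let $c_1,\dots,c_l\subset J$ be disjoint isotropic open discs such that each $\cS_j=c_1\cup\dots\cup c_j$ is compact and $c_j$ is properly embedded in $J\setminus\cS_{j-1}$. Let $e_0,e_1$ be formally isotopic contact embeddings of a neighborhood of $\cS_l$ into $Y$. Suppose that whenever $c_j$ is Legendrian, $e_i(c_j)$ is loose in $Y\setminus e_i(\cS_{j-1})$ for $i=0,1$. Then a compactly supported contact isotopy of $Y$ carries $e_0$ to $e_1$ near $\cS_l$.
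\end{lemma}

\begin{proof}
The hypotheses are preserved when $e_0$ is changed by an ambient contact isotopy. So by induction we may assume that $e_0=e_1$ near $\cS_{j-1}$ and that the formal isotopy is constant there.

The formal isotopy then restricts to a compactly supported formal isotropic isotopy of $c_j$ in the open manifold $Y\setminus e_0(\cS_{j-1})$. It also gives a family of framings of the formal conformal symplectic normal bundle. By (L2), the formal isotopy of $c_j$ is homotopic to a genuine one. We carry the framings along this homotopy.

By the parametric isotropic neighborhood theorem, the framed isotopy extends to an isotopy of germs of contact embeddings along $c_j$, from $e_0$ to $e_1$, which is constant near $\cS_{j-1}$. Extend it to a compactly supported contact isotopy of $Y\setminus e_0(\cS_{j-1})$, and apply that isotopy to $e_0$. Now $e_0=e_1$ near $\cS_j$. The homotopy given by (L2) extends to a deformation of the formal isotopy into one which is constant near $\cS_j$. This completes the induction.
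\end{proof}

\subsection{A skeleton for the unknot}\label{sec:skeleton}

Fix $r\geq2$ and $n\geq6r$. Identify the jet space $J^1S^n$ with $S^{2n+1}\setminus iS^n\subset\C^{n+1}$, equivariantly for $O(n+1)$. The zero section is the standard Legendrian unknot $S^n=S^{2n+1}\cap\R^{n+1}$.

Removing a point of $iS^n$ from the sphere leaves the standard $\R^{2n+1}$. So a Darboux chart in a contact manifold $Y$ gives an embedding $J^1S^n\to Y$. We call such an embedding, or a germ isotopic to it along a given compact set, \emph{standard}. If $Y$ is connected, any two standard germs differ by a contact isotopy of $Y$.

Embed $Q=(S^5)^r$ in $S^n$ as a product of round spheres of equal radii in the first $r$ blocks $\R^6$ of $\R^{n+1}$. It has a tubular neighborhood $D'\times Q$, where $D'$ is a disc of dimension $n-5r\geq2$. Permutations of the blocks act on this neighborhood by permuting the factors of $Q$ and acting orthogonally on $D'$.

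Let $u$ be the coordinate on $D'$, and let $D\subset D'$ be a smaller concentric open disc. Let $\chi(u)$ be a cutoff function which is supported in $D'$ and equals $1$ on $D$. Choose a $C^1$-small gradient vector field $\nu$ on $S^n$ which equals $-\delta u\,\partial_u$ on $D'\times Q$ and whose other zeros are non-degenerate of index $<n$.

Given integers $m_1,\dots,m_r\geq2$, set $h=h_{m_1}\oplus\dots\oplus h_{m_r}$ on $T^*Q$. Then $\mu=\lambda_{\can}+dh$ is the product of the forms $\lambda_{m_i}$. On $T^*S^n$ define
\[
\lambda=\lambda_{\can}-d\langle p,\nu\rangle+d(\chi h).
\]
Over $D\times Q$ this is the sum of $\mu$ and the Liouville form of a Weinstein handle with core $D$. Over $D'\times Q$ the $u$-component of the Liouville field is $-\delta u$, and elsewhere the Liouville field covers $\nu$. So $\lambda$ is a Weinstein form. Its zeros are those of $\nu$ away from $Q$ together with those of $\mu$ over $u=0$. The part of its skeleton over $D\times Q$ is $D\times\Sk(T^*Q,\mu)$.

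The $n$-dimensional cells of $\lambda$ are indexed by the subsets $I\subset\{1,\dots,r\}$. The cell $c_I$ is the one which over $D\times Q$ equals
\[
D\times C^1\times\dots\times C^r,\qquad C^i=\begin{cases}C_{m_i}&\text{if } i\in I,\\ C_\infty&\text{if } i\notin I.\end{cases}
\]
Write $c_{\mathrm{top}}$ for the cell with $I=\{1,\dots,r\}$. Its cocore is $T^*_0D\times D_{m_1}\times\dots\times D_{m_r}$.

Identify $J^1S^n$ with $(T^*S^n\times\R,\,dz+\lambda)$ by a shift in $z$. Let $\cS\subset J^1S^n$ be the skeleton of $\lambda$, placed at $z=0$. Order its cells so that every initial union is compact, with the subcritical cells first and then the $c_I$ in order of increasing $|I|$. This is possible because all of the cocores are properly embedded. Let $\cS_{<I}$ be the union of the cells preceding $c_I$.

\begin{prop}\label{prop:criterion}
Suppose that $\gcd(m_1,\dots,m_r)=1$, and let $e\colon J^1S^n\to Y$ be a standard embedding. Suppose that $e(c_I)$ is loose in $Y\setminus e(\cS_{<I})$ for every proper subset $I\subset\{1,\dots,r\}$. Then $Y$ is overtwisted.
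\end{prop}

\begin{proof}
The contact flow $(x,z)\mapsto(\phi^{-t}(x),e^{-t}z)$ carries every compact subset of $J^1S^n$ into any neighborhood of $\cS$. So a germ $e'$ of a contact embedding along $\cS$ determines an isotopy class $[e']$ of Legendrian spheres in $Y$. It is obtained by contracting the zero section, or any Legendrian isotopic to it, and then applying $e'$. The class $[e]$ is that of the standard unknot.

We first show that $[e']$ depends only on the germ of $e'$ along $\cS\setminus c_{\mathrm{top}}$. Let $H_t$ be a Hamiltonian on $T^*Q$ generating the isotopy of Lemma \ref{lem:coprime}. The flow of $\chi H_t$ on $T^*S^n$ preserves $u$, and over $u=0$ it acts on $T^*Q$ by that isotopy. It therefore moves the zero section off the cocore of $c_{\mathrm{top}}$. The Legendrian lift of the resulting Lagrangian sphere is isotopic to the zero section. It is contracted into any neighborhood of $\cS\setminus c_{\mathrm{top}}$, as required.

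Next we construct a germ $e_\infty$ whose class is loose. Since $\dim D\geq2$, we can stabilize the zero section of $J^1D$ along a domain of Euler characteristic zero. This gives a loose Legendrian disc which is formally isotopic to the zero section by a compactly supported formal isotopy \cite[Chapter 7]{CE}. Let $\kappa$ be a germ along the zero section of a contact embedding $J^1D\to J^1D$ onto a neighborhood of this disc. Choose it to be the identity near $\partial D$ and formally isotopic to the inclusion relative to $\partial D$.

Over $D\times Q$ we have $J^1S^n=J^1D\times(T^*Q,\mu)$. Define $e_\infty$ to be the composition of the lift $\kappa_{T^*Q}$ with $e$ over $D\times Q$, and to be $e$ elsewhere. The formal isotopy of $\kappa$ lifts to a formal isotopy from $e$ to $e_\infty$. By Lemma \ref{lem:product}, each $e_\infty(c_I)$ is loose in the complement of the images of all other cells.

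To identify $[e_\infty]$, replace $h$ by $sh$ for $s\in[0,1]$ in the definitions of $\mu$, $\lambda$ and $e_\infty$. The resulting Legendrian spheres vary continuously with $s$. For $s=0$ the skeleton is the zero section, and the sphere is the unknot with $D\times Q$ replaced by $\kappa(D)\times Q$. This sphere is loose by Lemma \ref{lem:product}. So $[e_\infty]$ is a class of loose Legendrians.

Finally, apply Lemma \ref{lem:hprinciple} to the complex $\cS\setminus c_{\mathrm{top}}$. It shows that $e$ and $e_\infty$ are ambient isotopic near this complex. By the first step $[e]=[e_\infty]$. So the standard unknot in $Y$ is loose, and $Y$ is overtwisted by (L3).
\end{proof}

\section{Tight manifolds with overtwisted sums}\label{sec:proof}

We keep $r$ and $n$ as in \S\ref{sec:skeleton}.

\subsection{The manifolds $Y_m$}

Let $N_*=J^1(D\times(S^5)^{r-1})$, a connected contact manifold of dimension $2n-9$. Splitting off the first factor of $Q$ gives
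\[
N_*\times T^*S^5=J^1(D\times Q)\subset S^{2n+1}.
\]
After a shift of the $z$-coordinate by $h_m$, this restricts to an embedding $\iota_m$ of $N_*\times X_m$ in $S^{2n+1}$. Fix $b\in N_*$ and put $\sigma=\iota_m(\{b\}\times\Sk(X_m))$. This is an isotropic complex of dimension $5$.

Let $N$ be $\R^{2n-9}$ with an overtwisted contact structure. Choose open balls $N_1\Subset N_2\Subset N$ such that $N_1$ contains an overtwisted disc. Take $\epsilon$ small enough for Corollary \ref{cor:NX} to apply to $N_2$. Attach an $X_m$-parametrized $1$-handle to
\[
S^{2n+1}\ \sqcup\ \big(N_2\times\Int(X_m)_\epsilon\big),
\]
joining $b$ to a point of $N_1$ away from the overtwisted disc. Call the resulting open contact manifold $Y_m^\circ$. It is $Z_m$-fillable by Corollary \ref{cor:NX} and Lemma \ref{lem:closure}.

The Liouville flow through the handle identifies $S^{2n+1}\setminus\sigma$ with a relatively compact open subset of $Y_m^\circ$. Under this identification, the restriction of $\iota_m$ to $(N_*\setminus\{b\})\times X_m$ extends to an embedding of $(N_*\#N_1)\times X_m$. Choose a compact set $K\subset Y_m^\circ$ containing $S^{2n+1}\setminus\sigma$ and the image of $(N_*\#N_1)\times\Sk(X_m)$.

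We define $Y_m$ to be the closed manifold which Proposition \ref{prop:closed} associates to $(Y_m^\circ,K)$. It contains a neighborhood of $K$ and has a $Z_m$-fillable infinite cyclic covering $\widetilde Y_m$.

\begin{prop}\label{prop:cells}
Let $m_1,\dots,m_r\geq2$ and define $\cS$ as in \S\ref{sec:skeleton}. Let $I\subset\{1,\dots,r\}$ and $i\notin I$. For every standard embedding $e\colon J^1S^n\to Y_{m_i}$, the Legendrian $e(c_I)$ is loose in the complement of $e(\cS_{<I})$.
\end{prop}

\begin{proof}
Write $m=m_i$ and $X=X_m$. It suffices to prove the statement for one standard germ along $\cS$.

Start in $S^{2n+1}$ and split off the $i$th factor of $Q$. This writes $J^1(D\times Q)$ as $N_i\times(T^*S^5,\lambda_m)$, where
\[
N_i=J^1D\times\prod_{j\neq i}(T^*S^5,\lambda_{m_j}).
\]
A shift in $z$ identifies $N_i$ with $N_*$. The resulting embedding $\iota$ of $N_*\times X$ differs from $\iota_m$ only by a contactomorphism of $N_*$ and by the transposition of the first and $i$th blocks of $\R^{n+1}$. This transposition lies in $U(n+1)$, so it is contact isotopic to the identity of $S^{2n+1}$.

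Choose a small Darboux ball $N_0\subset N_i$ around a point of the Legendrian $D\times\prod_{j\neq i}C^j$. We take it to meet the product of $D$ with the skeleta of the $\lambda_{m_j}$, $j\neq i$, in a Legendrian disc $\Lambda$. Then $N_0\times T^*S^5$ meets $\cS$ in
\[
\big(\Lambda\times\Sk(B_m)\big)\ \cup\ \big(\Lambda\times C_\infty\big)\ \cup\ \big(\Lambda\times C_m\big).
\]
The first piece is subcritical, the second lies in $c_I$, and the third lies in $c_{I\cup\{i\}}$. The last of these cells comes after $c_I$ in our ordering. Hence
\begin{equation}\label{eq:meet}
(\cS_{<I}\cup c_I)\cap(N_0\times T^*S^5)=\Lambda\times\Sk(X).
\end{equation}

Choose $b'\in N_0\setminus\Lambda$, so that $\{b'\}\times\Sk(X)$ is disjoint from $\cS$. Any two germs of Darboux charts in $N_*$ are isotopic. Lifting such an isotopy to the product with $X$, we find a contact isotopy of $S^{2n+1}$ whose time-one map $\Psi$ carries the germ of $\iota$ along $\{b'\}\times\Sk(X)$ to the germ of $\iota_m$ along $\{b\}\times\Sk(X)$. In particular $\Psi(\cS)$ is disjoint from $\sigma$. So $\Psi$ defines a germ $e$ along $\cS$ with values in $S^{2n+1}\setminus\sigma\subset Y_m$.

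This germ is standard in $Y_m$. Indeed, in $S^{2n+1}$ it is isotopic to a standard germ in a small Darboux ball disjoint from $\sigma$. The trace of $\cS$ under the isotopy has dimension $n+1$, and $(n+1)+5<2n+1$. So after a generic perturbation the trace misses $\sigma$.

By the construction of $Y_m$, the embedding $\Psi\circ\iota$ of $(N_0\setminus\{b'\})\times X$ extends to an embedding of $(N_0\#N_1)\times X$ in $Y_m$. The added part of $(N_0\#N_1)\times\Sk(X)$ lies outside of $S^{2n+1}\setminus\sigma$, so it misses $e(\cS)$. By \eqref{eq:meet}, a thin neighborhood $\cU$ of $(N_0\#N_1)\times\Sk(X)$ meets $e(\cS_{<I}\cup c_I)$ exactly in $\Lambda\times\Sk(X)$.

The complement of $\Lambda$ in $N_0\#N_1$ is overtwisted, so $\Lambda$ is loose there by (L3). Lemma \ref{lem:product}, applied with $C=C_\infty$, now gives a loose chart for $e(c_I)$ in $\cU$ which is disjoint from $e(\cS_{<I})$.
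\end{proof}

\subsection{Connected sums}

\begin{proof}[Proof of Theorem \ref{thm:gcd}]
Let $Y=Y_{m_1}\#\cdots\#Y_{m_k}$.

(1) Let $p$ be a prime dividing every $m_i$, and put $Z=Z_{m_1}\times\dots\times Z_{m_k}$. By Proposition \ref{prop:Zm}(1) and the K\"unneth formula, $SH(Z;\F_p)\neq0$. By Lemma \ref{lem:closure}, every $\widetilde Y_{m_i}$ is $Z$-fillable.

The coverings $\widetilde Y_{m_i}\to Y_{m_i}$ assemble to a covering $\widetilde Y\to Y$ whose deck group is free of rank $k$. Every compact subset of $\widetilde Y$ lies in a finite connected sum of copies of the $\widetilde Y_{m_i}$. So $\widetilde Y$ is $Z$-fillable by Lemma \ref{lem:closure}, and it is tight by Proposition \ref{prop:tight}. An overtwisted disc in $Y$ would lift to $\widetilde Y$, so $Y$ is tight.

The same argument applies with an additional Liouville fillable summand, which is $Z$-fillable and over which we take the trivial covering.

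(2) Repeat entries if necessary to extend $m_1,\dots,m_k$ to a list $m_1,\dots,m_r$, and define $\cS$ using this list. Let $I$ be a proper subset of $\{1,\dots,r\}$ and choose $i\notin I$. By Proposition \ref{prop:cells}, the summand $Y_{m_i}$ contains a standard germ $e$ and a loose chart for $e(c_I)$ which is disjoint from $e(\cS_{<I})$.

The connected sum does not depend on the point of $Y_{m_i}$ at which it is performed. So we may choose that point away from the Darboux chart defining $e$ and away from the loose chart. Then $e(c_I)$ is loose in $Y\setminus e(\cS_{<I})$.

All standard germs in $Y$ are ambient isotopic. So this conclusion holds for a single standard embedding and for every proper subset $I$. Proposition \ref{prop:criterion} shows that $Y$ is overtwisted.
\end{proof}

\end{document}
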